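\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\qed}{$\ \hfill\Box$\bigskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bt}{\widetilde B}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}{Definition}

\newenvironment{pf}{{Proof}.}{}

\begin{document}
\title{An upper bound for cluster expansions\\ (general case)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the expansion of a cluster monomial with respect to an arbitrary seed
in a skew-symmetrizable cluster algebra of geometric type. We prove that, if the
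extended exchange matrix has no zero column, each coefficient is bounded above by a
number that depends only on its position in the Newton polytope. In particular,
the numerator of the expansion is dominated term by term by
$\prod_p(1+x_p)^{\delta_p}$, where $\delta_p$ is its degree in $x_p$, and every
$F$-polynomial is dominated by $\prod_i(1+y_i)^{f_i}$, where $f$ is its
$f$-vector. For triangulated polygons, this recovers Schiffler's result that no
coefficient exceeds $1$.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

A cluster variable is a Laurent polynomial in the variables of any seed
\cite{FZ1}. For the cluster algebras of triangulated polygons, Schiffler
\cite{S} wrote this polynomial as a sum over paths and deduced that each of its
coefficients is $0$ or $1$. This conclusion has two halves. The lower bound is
positivity, which is now known for all skew-symmetrizable cluster algebras
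\cite{LS,GHKK}. The upper bound has had, as far as we know, no general
counterpart. The coefficients can be arbitrarily large already in rank two, and
the exchange relations give no evident estimate that is independent of the
exchange matrix and of the number of mutations.

This paper supplies the general upper bound. To a lattice point $m$ of a lattice
polytope $P$ we attach a finite dimensional algebra $A(P,m)$. Theorem
\ref{thm main} says that the coefficient of $x^m$ in a cluster monomial with
Newton polytope $P$ is at most $\dim A(P,m)$. The bound does not involve the
exchange matrix, and it implies explicit binomial and multinomial bounds, see
Corollaries \ref{cor num} and \ref{cor F}. One consequence is that, in every
skew-symmetrizable cluster algebra, the terms of an $F$-polynomial can be indexed
by distinct subsets of a set whose size is the sum of the entries of the
$f$-vector. For a polygon, this is the set of diagonals crossed by the given one.

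The binomial bound for $F$-polynomials can be read off from earlier work in three
situations. For arcs on surfaces, the terms correspond to sets of tiles of a
snake graph \cite{MSW}. In rank two, they correspond to sets of edges of a Dyck
path \cite{LLZ}. For an acyclic skew-symmetric initial seed, the coefficients
are Euler characteristics of quiver Grassmannians of rigid representations
\cite{CK}, whose cohomology is generated by tautological classes \cite{CEFR}.
These arguments depend on the special form of the seed. Moreover, the bound is
false for quiver Grassmannians of arbitrary representations, and even of generic
ones, see Remark \ref{rem K3}.

In our proof, a coefficient counts the solutions of a system of Bethe equations.
We let all solutions collide and find enough relations on the limit to bound
their number. That mutation acts on such equations is an idea from gauge theory
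\cite{BPZ}, and it resembles the reproduction procedure of Mukhin and Varchenko
\cite{MV}. Keel and Yu \cite{KY} have interpreted coefficients of theta functions
as counts of curves. Our use of the transposed exchange matrix is suggested by
the reciprocity results of \cite{C,CMMM}, and the algebra $A(P,m)$ is in the
spirit of the finite models of arc spaces in \cite{D}. We use none of these
results. The argument needs only basic facts on finite holomorphic maps, and it
gives the Laurent phenomenon and positivity along the way.

Two things are not achieved here. We do not give a combinatorial rule that
selects the subsets mentioned above. Also, our method says nothing about quantum
cluster algebras, whose positivity in the skew-symmetrizable case we leave open;
see \cite{T} for rank three.

\section{Cluster expansions and Newton polytopes}\label{sect 1}

Throughout, $N\ge n\ge1$ are integers, $\N=\{0,1,2,\ldots\}$ and
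$[b]_+=\max(b,0)$.

\subsection{Cluster algebras of geometric type}

We follow \cite{FZ4}. A \emph{seed} $\Sigma$ consists of algebraically
independent elements $x_1,\ldots,x_N$ and an $N\times n$ integer matrix
$\Bt=(b_{pj})$. The top $n\times n$ part $B$ is skew-symmetrizable, that is,
$d_ib_{ij}=-d_jb_{ji}$ for some positive integers $d_1,\ldots,d_n$. The mutation
in direction $k\le n$ replaces $x_k$ by
\[
x_k'=x_k^{-1}\Bigl(\prod_p x_p^{[b_{pk}]_+}+\prod_p x_p^{[-b_{pk}]_+}\Bigr)
\]
and replaces $\Bt$ by the matrix with entries
\begin{equation}\label{eq mut}
b'_{pj}=
\begin{cases}
-b_{pj}&\text{if $p=k$ or $j=k$,}\\
b_{pj}+[b_{pk}]_+[b_{kj}]_+-[-b_{pk}]_+[-b_{kj}]_+&\text{otherwise.}
\end{cases}
\end{equation}
A \emph{cluster monomial} is a monomial in the variables of some seed obtained
from $\Sigma$ by mutations, in which the first $n$ exponents are non-negative. We
write its expansion in $\Sigma$ as
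\[
u=\sum_{m\in\Z^N}c_m\,x^m .
\]
The \emph{Newton polytope} of $u$ is the convex hull of $\{m\mid c_m\ne0\}$.

The seed has \emph{principal coefficients} if $N=2n$ and the bottom part of $\Bt$
is the identity. In that case, setting $x_1=\cdots=x_n=1$ and $x_{n+i}=y_i$ in a
product $u$ of cluster variables from one cluster gives its
\emph{$F$-polynomial} $F(y_1,\ldots,y_n)$. The degrees $f_i=\deg_{y_i}F$ form the
\emph{$f$-vector}.

\subsection{The algebra of a lattice point}

Let $P\subset\R^N$ be a lattice polytope and let $m\in P\cap\Z^N$. For
$h\in\Z^N$, put
\[
a_h=\langle h,m\rangle-\min_{m'\in P}\langle h,m'\rangle\ \in\N .
\]
Take indeterminates $\omega_{p,r}$, for $1\le p\le N$ and $r\ge1$, and form the
power series
\[
W^h(s)=\prod_{p=1}^N\bigl(1+\omega_{p,1}s+\omega_{p,2}s^2+\cdots\bigr)^{h_p}.
\]

\begin{definition}\label{def A}
Let $A(P,m)$ be the quotient of $\C[\omega_{p,r}]$ by the coefficients of $s^r$
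in $W^h(s)$, for all $h\in\Z^N$ and all $r>a_h$.
\end{definition}

Thus $A(P,m)$ is the universal algebra over which every $W^h$ is a polynomial of
degree at most $a_h$. It is unchanged by affine automorphisms of $\Z^N$, and by
replacing $(P,m)$ with $(P\times\{0\},(m,0))$.

\begin{lem}\label{lem multi}
Let $H_1,\ldots,H_l$ be finite families of vectors that together generate $\Z^N$,
and suppose that each family has sum zero. Then
\[
\dim A(P,m)\ \le\ \prod_{j=1}^l\
\frac{\bigl(\sum_{h\in H_j}a_h\bigr)!}{\prod_{h\in H_j}a_h!}\ .
\]
\end{lem}

\begin{pf}
Since the families generate $\Z^N$, the algebra is generated by the coefficients
of the $W^h$ with $h$ in these families. For each $j$, the $W^h$ with $h\in H_j$
are polynomials of degree at most $a_h$, with constant term $1$ and with product
$1$. The universal algebra for these conditions is the cohomology ring of the
variety of flags with successive quotients of dimensions $a_h$. Its dimension is
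the $j$-th multinomial coefficient, and $A(P,m)$ is a quotient of the tensor
product of these $l$ rings.
\qed
\end{pf}

\subsection{The upper bound}

\begin{thm}\label{thm main}
Let $u$ be a cluster monomial in a skew-symmetrizable cluster algebra of
geometric type, and let $\Sigma$ be any seed whose matrix $\Bt$ has no zero
column. Let $u=\sum c_mx^m$ be the expansion of $u$ in $\Sigma$ and let $P$ be
its Newton polytope. Then, for all $m\in P\cap\Z^N$,
\[
0\ \le\ c_m\ \le\ \dim A(P,m).
\]
\end{thm}

\begin{rem}\textup{
The hypothesis on $\Bt$ cannot be dropped, since a zero column gives
$x_k'=2/x_k$. It always holds for principal coefficients.}
\end{rem}

\begin{rem}\label{rem F}\textup{
With principal coefficients, the exponents of $u$ have the form $(g+Be,e)$ for a
fixed $g\in\Z^n$, where $y^e$ runs over the monomials of $F$; see \cite{FZ4}, or
Lemma \ref{lem exp} below. Hence the theorem and Lemma \ref{lem multi} also hold
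for $F$-polynomials and their Newton polytopes in $\R^n$.}
\end{rem}

Section \ref{sect proof} contains the proof. The next example shows that the
bound can be attained at an interior point, and that $P$ alone does not determine
the coefficients.

\begin{example}\textup{
The polynomials
\[
(1+y_2)^3+y_1y_2^2(2+2y_2)+y_1^2y_2^3
\quad\text{and}\quad
(1+y_2)^3+y_1y_2^2(3+2y_2)+y_1^2y_2^3
\]
are $F$-polynomials for the Kronecker quiver and for type $G_2$, respectively.
Both have as Newton polytope the triangle $P$ with vertices $(0,0),(0,3),(2,3)$.
Let $m=(1,2)$. Then $a_h=1$ for $h=\pm(1,0)$, $(0,-1)$, $(-1,1)$ and $(-3,2)$. So
$W^{(1,0)}=1+\sigma s$ and $W^{(0,-1)}=1+\tau s$, and the other three vectors
give
\[
\sigma^2=0,\qquad \sigma^2+\sigma\tau+\tau^2=0,\qquad
6\sigma^2+6\sigma\tau+3\tau^2=0 .
\]
Therefore $A(P,m)$ is spanned by $1,\sigma,\tau$. The theorem says that, in any
cluster algebra of rank two, an $F$-polynomial with this Newton polytope has
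coefficient at most $3$ at $y_1y_2^2$. Type $G_2$ attains this value.}
\end{example}

\subsection{Binomial bounds}

For polynomials $G$ and $G'$, write $G\preceq G'$ if $G'-G$ has non-negative
coefficients. Apply Lemma \ref{lem multi} to the families $\{v_p,-v_p\}$, where
$v_1,\ldots,v_N$ is the standard basis, and to the single family
$\{v_1,\ldots,v_N,-\sum v_p\}$. Theorem \ref{thm main} then gives the following
two corollaries.

\begin{cor}\label{cor num}
In the situation of Theorem \ref{thm main}, write $u$ as a Laurent monomial times
a polynomial $G$ that is divisible by no $x_p$. Let $\delta_p$ be the degree of
$G$ in $x_p$ and let $\delta$ be its total degree. Then
\[
G\preceq\prod_{p=1}^N(1+x_p)^{\delta_p}
\qquad\text{and}\qquad
G\preceq(1+x_1+\cdots+x_N)^{\delta}.
\]
\end{cor}

\begin{cor}\label{cor F}
Let $F$ be the $F$-polynomial of a cluster monomial in any skew-symmetrizable
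cluster algebra. Then
\[
F\preceq\prod_{i=1}^n(1+y_i)^{f_i}.
\]
Equivalently, if $X=X_1\sqcup\cdots\sqcup X_n$ with $|X_i|=f_i$, there is a set
$\mathcal S$ of subsets of $X$ such that
\[
F=\sum_{S\in\mathcal S}\ \prod_{i=1}^n y_i^{|S\cap X_i|}.
\]
In particular $F(1,\ldots,1)\le2^{f_1+\cdots+f_n}$, and only finitely many
$F$-polynomials, over all exchange matrices, have a given $f$-vector.
\end{cor}

Equality holds for every $f$ when $B=0$. For a diagonal of a triangulated
polygon, $f_i$ is $1$ if the $i$-th diagonal of the triangulation is crossed and
$0$ otherwise \cite{MSW}. The matrix $\Bt$ of the polygon has rank $n$, so
Corollary \ref{cor F} contains the statement of \cite{S} that all coefficients
are $0$ or $1$.

\begin{rem}\label{rem K3}\textup{
If $B$ is skew-symmetric, the $F$-polynomial of a cluster variable is
$\sum_e\chi(\mathrm{Gr}_e(M))\,y^e$ for a representation $M$ of a quiver with
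potential \cite{DWZ}. Corollary \ref{cor F} says that
$\chi(\mathrm{Gr}_e(M))\le\prod_i\binom{\dim M_i}{e_i}$. This fails for other
representations. Let $M$ be a generic representation of dimension $(4,4)$ of the
quiver with four arrows from $1$ to $2$. Then $\mathrm{Gr}_{(1,3)}(M)$ is a
smooth quartic surface, whose Euler characteristic is $24>16$.}
\end{rem}

\section{Proof of Theorem \ref{thm main}}\label{sect proof}

We first attach numbers $\mu(e)$ to any pair $(B,g)$ and show that they are
compatible with mutation. For a suitable $g$, they are the coefficients of $u$.
For the transposed matrix, they provide the relations of $A(P,m)$.

\subsection{A system of equations}

Let $B$ be a skew-symmetrizable $n\times n$ matrix and let $g\in\Z^n$. We regard
$g$ as an extra column, $b_{i0}=g_i$, which mutates by (\ref{eq mut}). Let
$e\in\N^n$, put $e_0=1$, and choose an integer $D>\max(e_1,\ldots,e_n)$.

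We consider triples $(Q,\eps,\lambda)$, where $Q_i\in\C[t]$ is monic of degree
$e_i$, $\eps_i\in\C$, and $\lambda_i\in\C[t]$ has degree less than $D$, for
$1\le i\le n$. Put $Q_0=t$ and
\[
z_i=\eps_i\exp\lambda_i,\qquad
M_i^\pm=\prod_{j=0}^nQ_j^{[\pm b_{ij}]_+},\qquad
w_i=z_i\frac{M_i^+}{M_i^-},\qquad
H_i=M_i^-+z_iM_i^+ .
\]

\begin{definition}
A triple is a \emph{solution} if
\begin{itemize}
\item[\textup{(S1)}] the polynomial $Q_0Q_1\cdots Q_n$ has only simple roots;
\item[\textup{(S2)}] $w_i(\xi)=-1$ for every root $\xi$ of $Q_i$, $1\le i\le n$.
\end{itemize}
Let $Z=Z(e)$ be the closure of the set of solutions. Let
$\pi(Q,\eps,\lambda)=(\eps,\lambda)$, and let $o$ be the triple with
$Q_i=t^{e_i}$, $\eps=0$ and $\lambda=0$.
\end{definition}

Given (S1), condition (S2) says that $Q_i$ divides the entire function $H_i$.
Hence $Z$ is a union of irreducible components of the analytic set defined by
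these divisibilities, and we give it the reduced structure. The values of
$\lambda_i$ at the roots of $Q_i$ can be varied independently. So $Z$, if it is
not empty, has pure dimension $n+nD$, which is the dimension of the target of
$\pi$.

\begin{lem}\label{lem basic}
\begin{itemize}
\item[(a)] If $\eps_j=0$ at a point of $Z$, then $Q_j=t^{e_j}$ at that point.
\item[(b)] If $g\in\N^n$ and $e\ne0$, then $o\notin Z$.
\item[(c)] Take a solution with $\eps_k\ne0$, and replace $\lambda_k$ by
$\lambda_k+sQ_k$. The result is a solution. For all but countably many $s\in\C$,
the zeros of $H_k$ are then simple and none of them is a root of a $Q_j$ with
$0\le j\le n$, $j\ne k$.
\end{itemize}
\end{lem}

\begin{pf}
Given a solution and a root $\xi$ of $Q_1\cdots Q_n$, let $i(\xi)$ be the index
with $Q_{i(\xi)}(\xi)=0$. Let $C$ be any set of such roots, and multiply the
equations $|w_{i(\xi)}(\xi)|^{d_{i(\xi)}}=1$ over $\xi\in C$. Since
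$d_ib_{ij}+d_jb_{ji}=0$, the factors $|\xi-\xi'|$ with $\xi,\xi'\in C$ cancel,
and we obtain
\begin{equation}\label{eq recip}
\prod_{\xi\in C}\Bigl(|z_{i(\xi)}(\xi)|\ |\xi|^{g_{i(\xi)}}
\prod_{\xi'\notin C}|\xi-\xi'|^{b_{i(\xi)i(\xi')}}\Bigr)^{d_{i(\xi)}}=1 .
\end{equation}

(a) Suppose that $Q_j$ has a root $\xi_0\ne0$. Approach the point by solutions
and let $C$ be the set of roots that tend to $\xi_0$. Every factor of
(\ref{eq recip}) stays bounded and one of them tends to $0$, a contradiction.

(b) Approach $o$ by solutions and let $C$ be the set of all roots. The left side
of (\ref{eq recip}) again tends to $0$.

(c) The values of $\lambda_k$ at the roots of $Q_k$ do not change, so we still
have a solution. Since $M_k^+$ and $M_k^-$ are coprime, the new zeros of $H_k$
are the points where $w_k\exp(sQ_k)=-1$. A given point with $Q_k\ne0$ is such a
zero for only countably many $s$. A root of $Q_k$ is a multiple zero for exactly
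one $s$. A multiple zero elsewhere forces $s$ to be a critical value of a local
branch of $Q_k^{-1}\log(-1/w_k)$, and there are only countably many such values.
\qed
\end{pf}

We use the following standard facts, see \cite{Ch}. If a point $p\in Z$ is
isolated in its fibre, then $\pi$ maps a neighbourhood of $p$ onto a ball as a
finite branched covering, with $p$ the only point over $\pi(p)$. The number of
sheets is the \emph{local degree} $\deg_p\pi$. We put $\deg_p\pi=0$ if
$p\notin Z$. For such a covering, the sum of the local degrees is the same in all
fibres. Also, $\deg_p\pi$ does not change when $\pi$ varies in a holomorphic
family of maps for which $p$ is the only point of its fibre in a fixed
neighbourhood. We call the last fact \emph{homotopy invariance}.

By Lemma \ref{lem basic}(a), the following definition makes sense.

\begin{definition}
Put $\mu(e)=\mu_{B,g}(e)=\deg_o\pi\in\N$.
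\end{definition}

Clearly $\mu(0)=1$. For instance, if $n=1$ and $g=-f<0$, the roots of $Q_1$ are
chosen among the $f$ small solutions of $t^f=-z_1(t)$, and $\mu(e)=\binom fe$.

The number $\mu(e)$ does not depend on $D$. Indeed, write a polynomial
$\lambda_i$ of degree at most $D$ as $\lambda_i^0+\kappa_it^{D-e_i}Q_i$ with
$\deg\lambda_i^0<D$. This identifies the space $Z$ for $D+1$ with the product of
$\C^n$ and the space $Z$ for $D$. The two resulting projections agree where all
$Q_i=t^{e_i}$, so Lemma \ref{lem basic}(a) and homotopy invariance apply to the
linear family joining them.

\subsection{Mutation}

Fix $k\in\{1,\ldots,n\}$, and use primes for objects attached to the mutation
$(B',g')$ of $(B,g)$ in direction $k$. A bar over a vector means that its $k$-th
entry is omitted. Given $\bar e$, put
\[
\alpha=\sum_{j=0}^n[-b_{kj}]_+e_j,\qquad \beta=\sum_{j=0}^n[b_{kj}]_+e_j .
\]
These numbers do not depend on $e_k$, and $\alpha'=\beta$, $\beta'=\alpha$.

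Let $\Gamma=\Gamma(e)$ be the set of triples such that
\begin{itemize}
\item $\eps_j=0$ and $Q_j=t^{e_j}$ for $j\ne k$;
\item $\eps_k\notin\{0,-1\}$ and $\lambda_k=0$;
\item $Q_k=t^{e_k-a}E$, where $E$ is a monic divisor of $t^{\alpha-\beta}+\eps_k$
of degree $a\le e_k$ if $\alpha>\beta$, and $E=1$, $a=0$ if $\alpha\le\beta$.
\end{itemize}
The map $\pi$ makes $\Gamma$ a finite covering of the connected set
$\pi(\Gamma)$.

\begin{lem}\label{lem Gamma}
\begin{itemize}
\item[(a)] Near a point $\gamma\in\Gamma$, the set $Z\cap\{\bar\eps=0\}$ lies in
a graph over $(\eps_k,\lambda)$, on which $Q$ depends only on
$(\eps_k,\lambda_k)$.
\item[(b)] If $b\in\pi(\Gamma)$ is close to $0$, all points of $\Gamma$ over $b$
are close to $o$, and they include all points of $Z$ near $o$ over $b$.
\item[(c)] For every $b\in\pi(\Gamma)$, we have
$\mu(e)=\sum_{\gamma\in\Gamma,\ \pi(\gamma)=b}\deg_\gamma\pi$.
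\item[(d)] If $\alpha\le\beta$ and $e_k>\alpha$, then $\mu(e)=0$.
\end{itemize}
\end{lem}

\begin{pf}
By Lemma \ref{lem basic}(a), on $Z\cap\{\bar\eps=0\}$ we have $Q_j=t^{e_j}$ for
$j\ne k$, and $Q_k$ divides $H_k=t^\alpha+z_kt^\beta$. Near $\gamma$, this
function vanishes at $0$ to order exactly $\min(\alpha,\beta)$, and it has one
simple zero near each root of $E$. This proves (a). If $\lambda_k=0$ and $\eps_k$
is small, the small non-zero zeros of $H_k$ are the roots of
$t^{\alpha-\beta}+\eps_k$ when $\alpha>\beta$, and there are none otherwise. This
proves (b), and hence (c) for $b$ close to $0$. By (a), the local degree is
locally constant on $\Gamma$, so (c) holds for all $b$. In the situation of (d),
$Q_k$ does not divide $H_k$ on $\Gamma$, so $\Gamma\cap Z=\emptyset$.
\qed
\end{pf}

Suppose now that $\alpha\ge\beta$, and let $\gamma\in\Gamma(e)$. If
$e_k-a>\beta$, then $Q_k$ does not divide $H_k$ and $\gamma\notin Z$. Otherwise,
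define $e'$ by $\bar e'=\bar e$ and $e_k'=\beta-(e_k-a)$, and assume that
$D>e_k'$. We construct a local isomorphism between $Z(e)$ and $Z'(e')$.

For triples near $\gamma$, Weierstrass preparation on a small disc around $t=0$
gives $H_k=H^{\rm in}V$, where $H^{\rm in}$ is monic of degree $\beta$ and $V$
has no zeros. Let $\widetilde E$ be the monic polynomial whose roots are the
zeros of $H_k$ near the roots of $E$, and put $U=\widetilde E/V$. These functions
depend holomorphically on $\bar Q$, $\eps_k$ and $\lambda_k$, and on nothing
else. The polynomial $Q_k$ divides $H_k$ if and only if $Q_k=\widetilde EG$ for a
monic divisor $G$ of $H^{\rm in}$. In that case, put $Q_k'=H^{\rm in}/G$, and
$Q_j'=Q_j$ for $j\ne k$. Then
\begin{equation}\label{eq QQ}
Q_kQ_k'=UH_k=UM_k^-(1+w_k)=Uz_kM_k^+(1+w_k^{-1}).
\end{equation}
Put $\tilde z_k=z_k^{-1}$, and $\tilde z_j=z_jz_k^{[b_{jk}]_+}U^{b_{jk}}$ for
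$j\ne k$. Let $\tilde w_i=\tilde z_i\prod_{l=0}^n(Q_l')^{b'_{il}}$. Substitute
for $Q_k$ in $w_j$, using the last expression in (\ref{eq QQ}) if $b_{jk}>0$ and
the preceding one if $b_{jk}<0$. By (\ref{eq mut}), this gives
\begin{equation}\label{eq w}
w_k=\tilde w_k^{-1},\qquad
w_j=\tilde w_j\,w_k^{-[b_{jk}]_+}(1+w_k)^{b_{jk}}\quad(j\ne k).
\end{equation}
Finally, choose a branch of $\log U$, let $r_j$ be its remainder modulo
$t^{D-e_j}Q_j$, and put
\[
\eps_k'=\eps_k^{-1},\quad\lambda_k'=-\lambda_k,\quad
\eps_j'=\eps_j\eps_k^{[b_{jk}]_+},\quad
\lambda_j'=\lambda_j+[b_{jk}]_+\lambda_k+b_{jk}r_j\quad(j\ne k).
\]
Then $z_k'=\tilde z_k$ and
\begin{equation}\label{eq cong}
z_j'\equiv\tilde z_j\pmod{t^{D-e_j}Q_j}\qquad(j\ne k).
\end{equation}
Write $\Psi(Q,\eps,\lambda)=(Q',\eps',\lambda')$. The point
$\gamma'=\Psi(\gamma)$ lies in $\Gamma'(e')$. Conversely, if
$0\le e_k'\le\beta$, every point of $\Gamma'(e')$ arises in this way from a point
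$\gamma$ with $a=0$, because $\lambda_j\mapsto\lambda_j'$ is a translation when
$\bar Q,\eps_k,\lambda_k$ are fixed.

\begin{lem}\label{lem iso}
The map $\Psi$ induces an isomorphism of germs $(Z,\gamma)\to(Z',\gamma')$, and
$\deg_\gamma\pi=\deg_{\gamma'}\pi'=\mu'(e')$.
\end{lem}

\begin{pf}
Since $H_k'=H_k/z_k$, the map $\Psi$ is an isomorphism from the germ where $Q_k$
divides $H_k$ to the germ where $Q_k'$ divides $H_k'$. Its inverse is given by
$Q_k=\widetilde EH^{\rm in}/Q_k'$ and by solving successively for the parameters.

Suppose that both $Q$ and $Q'$ satisfy (S1), and let $\xi$ be a root of $Q_j$,
where $j\ne0,k$. If $b_{jk}>0$, then $b_{kj}<0$ and $w_k$ has a pole at $\xi$. If
$b_{jk}<0$, then $w_k(\xi)=0$. In all cases, (\ref{eq w}) and (\ref{eq cong})
give $w_j(\xi)=w_j'(\xi)$. So one triple is a solution if and only if the other
is. By Lemma \ref{lem basic}(c), applied on both sides, the solutions for which
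the other triple also satisfies (S1) are dense in each germ. This proves the
first statement.

For $s\in\C$, let $\pi_s$ be obtained from $\pi$ by replacing $\lambda_j$ with
$\lambda_j+sb_{jk}r_j$ for all $j\ne k$. Then $\pi_0=\pi$, and $\pi'\circ\Psi$ is
$\pi_1$ followed by a local isomorphism of the parameter space. On the fibre of
$\pi_s$ through $\gamma$, we have $\bar\eps=0$, and $\eps_k,\lambda_k$ are fixed.
Hence $Q$ is fixed by Lemma \ref{lem Gamma}(a), and so are the $r_j$ and the
$\lambda_j$. Homotopy invariance gives $\deg_\gamma\pi=\deg_{\gamma'}\pi'$. As
$\alpha'\le\beta'$, the point $\gamma'$ is the only point of $\Gamma'$ in its
fibre, and Lemma \ref{lem Gamma}(c) gives $\deg_{\gamma'}\pi'=\mu'(e')$.
\qed
\end{pf}

We now drop the assumption $\alpha\ge\beta$, and put
$\varphi_{\bar e}(y)=\sum_{e_k\ge0}\mu(e)\,y^{e_k}$.

\begin{lem}\label{lem string}
The series $\varphi_{\bar e}$ and $\varphi'_{\bar e}$ are polynomials, and
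\begin{equation}\label{eq string}
\varphi_{\bar e}(y)=y^\beta(1+y)^{\alpha-\beta}\,\varphi'_{\bar e}(y^{-1}).
\end{equation}
\end{lem}

\begin{pf}
The identity is unchanged when the two sides of the mutation are exchanged, so we
may assume $\alpha\ge\beta$. By Lemma \ref{lem Gamma}(d), $\varphi'_{\bar e}$ has
degree at most $\beta$. For $a\le e_k$, a fibre of $\Gamma$ has
$\binom{\alpha-\beta}{a}$ points with $\deg E=a$. Lemmas \ref{lem Gamma}(c) and
\ref{lem iso} therefore give
\[
\mu(\bar e,e_k)=\sum_{a\ge0}\binom{\alpha-\beta}{a}\,\mu'(\bar e,\beta-e_k+a),
\]
where $\mu'$ is zero if its last argument is negative. This is (\ref{eq string}).
\qed
\end{pf}

Let $u$ be a cluster monomial. Choose a seed $\Sigma_0$ in which $u$ is a
monomial as in section \ref{sect 1}, and a sequence of mutations from $\Sigma_0$
to $\Sigma$. Adjoin the exponent vector of $u$ to the matrix of $\Sigma_0$ as
column $0$, and mutate it by (\ref{eq mut}). In each seed of the sequence, this
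gives a vector $g=(b_{p0})\in\Z^N$. Let $\mu$ be the function attached to $B$ and
the first $n$ entries of $g$.

\begin{lem}\label{lem exp}
In each seed of the sequence, $\mu$ has finite support and
\[
u=\sum_{e\in\N^n}\mu(e)\,x^{g+\Bt e}.
\]
\end{lem}

\begin{pf}
In $\Sigma_0$, this is Lemma \ref{lem basic}(b). Put
$\hat y_j=\prod_px_p^{b_{pj}}$ for $0\le j\le n$, so that $\hat y_0=x^g$. The
exchange relation and (\ref{eq mut}) give $\hat y_k'=\hat y_k^{-1}$ and
$\hat y_j'=\hat y_j\hat y_k^{[b_{kj}]_+}(1+\hat y_k)^{-b_{kj}}$ for $j\ne k$.
Together with (\ref{eq string}), this yields, for each $\bar e$,
\[
\varphi_{\bar e}(\hat y_k)\prod_{j\ne k}\hat y_j^{e_j}
=\varphi'_{\bar e}(\hat y_k')\prod_{j\ne k}(\hat y_j')^{e_j},
\]
where the products include $j=0$. Moreover, $\varphi_{\bar e}=0$ if and only if
$\varphi'_{\bar e}=0$. Summing over $\bar e$ gives the induction step.
\qed
\end{pf}

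\subsection{The dual series}

Let $(B,g)$ be arbitrary again, and let
$\eta=(\eta_0,\ldots,\eta_n)\in\Z^{n+1}$. Let $\mu^\vee$ be the function attached
to the transposed matrix $B^T$ and the vector $(\eta_1,\ldots,\eta_n)$. Put
$Q^\eta=\prod_{j=0}^nQ_j^{\eta_j}$, and consider the formal sum
\[
\Theta=\sum_{v\in\N^n}\mu^\vee(v)\,Q^\eta w^v .
\]
Each term is meromorphic in $t$, with poles only at the roots of the $Q_j$. Let
$\Res$ denote the sum of all residues in $\C$. Then $\Res(t^\ell Q^\eta w^v)$ is
a holomorphic function of $(Q,\eps,\lambda)$, and it is divisible by $\eps^v$.

\begin{definition}
We say that $\Theta$ is \emph{regular for $e$} if, for all $D$ and all
$\ell\ge0$,
\begin{equation}\label{eq reg}
\sum_v\mu^\vee(v)\Res(t^\ell Q^\eta w^v)=0
\end{equation}
in the completed local ring of $Z(e)$ at $o$. This holds trivially if
$o\notin Z(e)$.
\end{definition}

Under mutation in direction $k$, put $\eta_k'=-\eta_k$ and
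\begin{equation}\label{eq eta}
\eta_j'=\eta_j+[b_{kj}]_+[\eta_k]_+-[-b_{kj}]_+[-\eta_k]_+
\qquad(0\le j\le n,\ j\ne k).
\end{equation}
This rule is an involution. On $(\eta_1,\ldots,\eta_n)$, it is the mutation of a
column adjoined to $B^T$.

\begin{lem}\label{lem reg}
The series $\Theta$ is regular for all $e$ if and only if $\Theta'$ is regular
for all $e'$.
\end{lem}

\begin{pf}
Fix $\bar e$. By symmetry, it suffices to assume $\alpha\ge\beta$ and to prove
the equivalence for the vectors $e,e'$ with $\bar e'=\bar e$. Group the terms of
$\Theta$ according to $\bar v$:
\[
\Theta=\sum_{\bar v}\Theta_{\bar v},\qquad
\Theta_{\bar v}=Q^\eta\,\varphi^\vee_{\bar v}(w_k)\prod_{j\ne k}w_j^{v_j}.
\]
By Lemma \ref{lem string} for $B^T$, each $\Theta_{\bar v}$ is a finite sum.
Hence (\ref{eq reg}) makes sense in the completed local ring at any point of $Z$
with $\bar\eps=0$.

\emph{Step 1. For fixed $D$, the equations \textup{(\ref{eq reg})} hold at $o$ if
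and only if they hold at all points of $\Gamma\cap Z$.}
Let $Z_1\to\Delta$ be one of the local branched coverings of a ball, with $d$
sheets, centred at $o$ or at a point of $\Gamma$. Choose a holomorphic function
$\chi$ that separates the points of one unramified fibre. The map
\[
\pi_*\OO_{Z_1}\to\OO_\Delta^{\,d},\qquad
\psi\mapsto\bigl(\operatorname{Tr}(\chi^j\psi)\bigr)_{0\le j<d},
\]
is $\OO_\Delta$-linear. It is injective on every stalk, by Vandermonde's
determinant, and it remains injective after completion. It sends the left side of
(\ref{eq reg}) to a vector of formal power series in $\bar\eps$, whose
coefficients are holomorphic on the connected set $\Delta\cap\{\bar\eps=0\}$. By
the identity theorem, (\ref{eq reg}) holds at all points of $Z_1$ over one point
of this set if and only if it does so over every point. By Lemma
\ref{lem Gamma}(a), the validity of (\ref{eq reg}) is therefore locally constant
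on $\Gamma$. Every component of $\Gamma$ covers $\pi(\Gamma)$, so Lemma
\ref{lem Gamma}(b) completes this step. The same argument applies to $\Theta'$
and $\Gamma'$.

\emph{Step 2. Comparison at corresponding points.}
Let $\gamma\in\Gamma\cap Z$ and $\gamma'=\Psi(\gamma)$, and let $(\OO,\mm)$ be
their common local ring. Put
\[
\alpha^\vee=[-\eta_k]_++\sum_{j=1}^n[-b_{jk}]_+v_j,\qquad
\beta^\vee=[\eta_k]_++\sum_{j=1}^n[b_{jk}]_+v_j .
\]
The exponent of $Q_k$ in $\Theta_{\bar v}$ is $\beta^\vee-\alpha^\vee$. If it is
negative, then $\varphi^\vee_{\bar v}(w_k)$ is divisible by
$(1+w_k)^{\alpha^\vee-\beta^\vee}$, by (\ref{eq string}) for $B^T$. As $1+w_k$
vanishes at the roots of $\widetilde E$, the function $\Theta_{\bar v}$ has no
poles there. So only poles near $t=0$ contribute to $\Res$. For $L\ge1$, every
$Q_j$ is invertible in $(\OO/\mm^L)((t))$, and only finitely many
$\Theta_{\bar v}$ are non-zero in this ring. Thus the equations (\ref{eq reg})
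hold modulo $\mm^L$ at $\gamma$ if and only if
\[
\Theta\in(\OO/\mm^L)[[t]].
\]
The same criterion holds for $\Theta'$ at $\gamma'$.

From (\ref{eq QQ}) and (\ref{eq eta}), we get
\[
Q^\eta=K\,(Q')^{\eta'}w_k^{-[\eta_k]_+}(1+w_k)^{\eta_k},\qquad
K=U^{\eta_k}z_k^{[\eta_k]_+}.
\]
Combining this with (\ref{eq w}) and with (\ref{eq string}) for $B^T$, we find
$\Theta_{\bar v}=K\,\widetilde\Theta'_{\bar v}$, where $\widetilde\Theta'$ is
$\Theta'$ with $z'$ replaced by $\tilde z$. The factor $K$ is a unit of
$\OO[[t]]$ and does not depend on $\bar v$. Modulo $\mm^L$, only finitely many
monomials in the $Q_j'$ occur in $\Theta'$, and their pole orders are bounded
independently of $D$ and $\gamma$. By (\ref{eq cong}), there is therefore a
number $D(L)$ such that, for $D\ge D(L)$, the series $\Theta'$ and
$\widetilde\Theta'$ have the same polar part modulo $\mm^L$. For such $D$, the
equations (\ref{eq reg}) hold modulo $\mm^L$ at $\gamma$ if and only if their
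primed versions hold modulo $\mm^L$ at $\gamma'$.

\emph{Step 3. Conclusion.}
Suppose that $\Theta'$ is regular for all $e'$. Fix a degree bound $D_0$, a point
$\gamma\in\Gamma\cap Z$ for this bound, and an integer $L$. For large $D$, the
space $Z$ for $D_0$ is contained in the space $Z$ for $D$. There, Steps 1 and 2
show that (\ref{eq reg}) holds modulo $\mm^L$ at $\gamma$, and this restricts to
the smaller space. Since $L$ is arbitrary, Step 1 shows that $\Theta$ is regular.
The converse is proved in the same way, starting from a point of
$\Gamma'\cap Z'$. Such a point has $e_k'\le\beta$, so it is of the form
$\Psi(\gamma)$ for every large $D$.
\qed
\end{pf}

We return to the sequence of seeds attached to $u$, and write
$\eta\cdot e=\sum_{j=0}^n\eta_je_j$.

\begin{lem}\label{lem rel}
In any seed of the sequence, suppose that $\eta\cdot e\ge0$ whenever $\mu(e)>0$.
Then $\Theta$ is regular for all $e$.
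\end{lem}

\begin{pf}
In $\Sigma_0$, only $e=0$ has to be considered. There $\eta_0\ge0$ and
$w_i=z_it^{g_i}$ with $g_i\ge0$, so the terms of $\Theta$ have no poles.

For the induction step, let the primed seed be the preceding one. By Lemma
\ref{lem reg}, it suffices to show that $\eta'\cdot e'\ge0$ whenever
$\mu'(e')>0$. Put $\bar e=\bar e'$. By (\ref{eq eta}),
\[
\eta'\cdot e'=\sum_{j\ne k}\eta_je_j+
\begin{cases}
\eta_k(\beta-e_k')&\text{if }\eta_k\ge0,\\
\eta_k(\alpha-e_k')&\text{if }\eta_k\le0.
\end{cases}
\]
We now use (\ref{eq string}) and the fact that $\mu$ and $\mu'$ are non-negative.
If $\alpha\ge\beta$, then $\mu(\bar e,e_k)>0$ both for $e_k=\beta-e_k'$ and for
$e_k=\alpha-e_k'$. If $\alpha\le\beta$, then $\mu(\bar e,e_k)>0$ for some $e_k$
with $\alpha-e_k'\le e_k\le\beta-e_k'$. In both cases,
$\eta'\cdot e'\ge\eta\cdot e$ for some $e$ with $\mu(e)>0$.
\qed
\end{pf}

\subsection{Colliding the solutions}

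Proof of Theorem \ref{thm main}.
Let $I$ be the finite set of all $e$ with $\mu(e)>0$ and $g+\Bt e=m$. By Lemma
\ref{lem exp},
\[
c_m=\sum_{e\in I}\mu(e)\ge0,
\]
and $P$ is the convex hull of the points $g+\Bt e$ with $\mu(e)>0$. We may assume
$c_m>0$. Choose one $D$ for all $e\in I$. Let $(\OO,\mm)$ now be the local ring
of the parameter space at $(\eps,\lambda)=(0,0)$, and put
\[
R=\prod_{e\in I}\OO_{Z(e),o}.
\]
This is a finite $\OO$-algebra. It corresponds to a branched covering of a small
ball with $c_m$ sheets.

For $1\le p\le N$, expand at $t=\infty$:
\[
W_p=\prod_{j=0}^nQ_j^{b_{pj}}
=t^{m_p}\bigl(1+\omega_{p,1}t^{-1}+\omega_{p,2}t^{-2}+\cdots\bigr).
\]
This defines elements $\omega_{p,r}\in R$. Note that $w_i=z_iW_i$ for $i\le n$.
Let $R_0\subset R$ be the $\OO$-subalgebra generated by the $\omega_{p,r}$. It is
a finite $\OO$-module. We will show that
\begin{equation}\label{eq final}
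c_m\ \le\ \dim_\C R_0/\mm R_0\ \le\ \dim A(P,m).
\end{equation}

For the first inequality, consider a general fibre of the covering. It has $c_m$
points, all of which are solutions. By Lemma \ref{lem basic}(c), we may assume
that at these points $w_l(\xi)\ne-1$ whenever $\xi$ is a root of $Q_k$ and
$l\ne k$. Indeed, the failure of this condition defines a nowhere dense analytic
set, whose image in the ball is again nowhere dense. Since $\Bt$ has no zero
column, the non-zero zeros and poles of $W_1,\ldots,W_N$ are exactly the roots of
$Q_1\cdots Q_n$. Such a point $\xi$ is a root of $Q_k$ if and only if
$z_k(\xi)W_k(\xi)=-1$. Hence the $W_p$ determine $e$ and $Q$, and some linear
combination $\omega$ of the $\omega_{p,r}$ takes $c_m$ distinct values on the
fibre. The discriminant of these values is holomorphic on the ball and is not
identically zero. So $1,\omega,\ldots,\omega^{c_m-1}$ are linearly independent
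over $\OO$. Therefore the module $R_0$ needs at least $c_m$ generators, and
Nakayama's lemma gives the first inequality.

For the second inequality, let $h\in\Z^N$ and put
\[
\eta_j=\sum_{p=1}^Nh_pb_{pj}\quad(1\le j\le n),\qquad
\eta_0=\langle h,g\rangle-\min_{m'\in P}\langle h,m'\rangle .
\]
Then $\eta\cdot e=\langle h,g+\Bt e\rangle-\min_P\langle h,\cdot\,\rangle\ge0$
whenever $\mu(e)>0$. By Lemma \ref{lem rel}, equation (\ref{eq reg}) holds in the
completion $\widehat R$, for every $\ell\ge0$. Moreover,
\[
Q^\eta=t^{a_h}\,W^h(t^{-1}),
\]
with $W^h$ as in Definition \ref{def A}. So the term $v=0$ of (\ref{eq reg}) is
the coefficient of $s^{a_h+\ell+1}$ in $W^h(s)$.

Now consider a term with $v\ne0$. Compute $\Res$ on a large circle, expanding the
$W_p$ in powers of $t^{-1}$ and the exponentials in powers of $t$. The result is
$\eps^v$ times a series $\sum_{r\ge0}\kappa_r\Omega_r$. Here $\kappa_r$ is a
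polynomial in the coefficients of $\lambda$, and $\Omega_r$ is a polynomial in
the $\omega_{p,r'}$ of weight $r$, where $\omega_{p,r'}$ has weight $r'$. These
polynomials are the same for all $e\in I$, since the exponents of $t$ depend only
on $m$. The element $\Omega_r$ is homogeneous of degree $r$ in the roots of the
$Q_j$, so it tends to $0$ in $\widehat R$ as $r\to\infty$. Every finite submodule
of $\widehat R$ over the completion of $\OO$ is closed. Hence the term lies in
$\eps^v\widehat R_0$, and the sum of all terms with $v\ne0$ lies in
$\mm\widehat R_0$.

Thus all the defining relations of $A(P,m)$ hold in
$\widehat R_0/\mm\widehat R_0=R_0/\mm R_0$. This algebra is generated by the
$\omega_{p,r}$, so it is a quotient of $A(P,m)$. This proves (\ref{eq final}) and
the theorem.
\qed

\end{document}
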